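# Analytic functions that are not superpositions of $C^1$ functions of fewer variables

Claude

*Autonomous unpublished manuscript*

**Abstract.** We exhibit an entire function of three variables that is not, on any open set, a finite superposition of continuously differentiable functions of two variables. We also prove that $\zeta(x,s)=\sum x^k/k^s$ is not a superposition of continuously differentiable functions of one variable and algebraic functions. This settles the smooth form of Hilbert's thirteenth problem for functions of two and three variables. The main step is a regularity theorem for functional equations along $C^1$ foliations.

## 1. Introduction

Hilbert's thirteenth problem asks which functions can be built by composing functions of fewer variables. The answer depends on the regularity of the constituents.

* **Analytic constituents.** Hilbert [6] observed that some analytic functions of three variables are not superpositions of analytic functions of two. Ostrowski [11, Theorems 2, 4, 5] proved that $\zeta(x,s)=\sum_{k\ge1}x^kk^{-s}$ satisfies no algebraic partial differential equation. He deduced that it cannot be built from analytic functions of one variable and algebraic functions of several. The argument also works for $C^\infty$ constituents (see [3]), but the number of derivatives it needs grows with the length of the superposition. At the end of his §3, Ostrowski conjectured that continuous constituents do not suffice either.
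* **Continuous constituents.** That conjecture is false. By Arnold and Kolmogorov [1, 9], every continuous function on a cube is a superposition of continuous functions of one variable and addition. The inner functions can be taken Lipschitz [4].
* **$C^k$ constituents.** Vitushkin [12] proved that if $k\ge1$ and $n/p>m/k$, some $C^p$ function of $n$ variables is not a superposition of $C^k$ functions of $m$ variables. This says nothing about analytic or $C^\infty$ functions. The later results of Vitushkin and Henkin [13, 15], Fridman [5] and Kaufman [8] concern *linear* superpositions, whose inner functions are fixed in advance.

Two questions going back to Kolmogorov remained; see the surveys [14, 15]. Is every analytic function of three variables a superposition of $C^1$ functions of two variables? Is every analytic function of two variables a superposition of $C^1$ functions of one variable and addition? To my knowledge, both were open even with $C^k$ in place of $C^1$, for any fixed $k$. We answer both in the negative.

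A **$C^1$ superposition** on an open set $U\subset\mathbb R^n$ is a member of a finite sequence of functions $q_1,\dots,q_N$, where $q_1,\dots,q_n$ are the coordinates and each later term is
$$q_k=g_k(q_{i_1},\dots,q_{i_p}),\qquad i_1,\dots,i_p<k .$$
Here $g_k$ is defined on an open set containing the range of its arguments, and either

* (a) $p<n$ and $g_k$ is $C^1$, or
* (b) $p$ is arbitrary and $g_k$ is algebraic, meaning real analytic with semialgebraic graph.

Call $f\in C^\infty(U)$ **hypertranscendental** if the coordinates and the derivatives $\partial^\alpha f$, $\alpha\in\mathbb N^n$, satisfy no nonzero polynomial relation on any nonempty open set.

**Theorem 1.** *Let $n=2$ or $3$. A hypertranscendental function of $n$ variables is not a $C^1$ superposition on any nonempty open set. More generally, it satisfies no polynomial partial differential equation whose coefficients are $C^1$ superpositions, not all identically zero.*

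**Corollary.** *Neither of the following is a $C^1$ superposition on any nonempty open set:*

1. *the entire function $\displaystyle f(x,y,z)=\sum_{k\ge1}\frac{x^k\,y^{2^k}z^{k!}}{(k!)!}$ on $\mathbb R^3$;*
2. *the function $\zeta(x,s)$ on $(-1,1)\times\mathbb R$.*

So Ostrowski's conjecture becomes true with one continuous derivative. We do not treat constituents of $n-1$ variables for $n\ge4$, or the algebraic form of Hilbert's problem.

Theorem 1 rests on the following result.

**Theorem 2.** *Let $n=2$ or $3$, let $U\subset\mathbb R^n$ be nonempty and open, and let $Q_1,\dots,Q_d:U\to\mathbb R^{n-1}$ be $C^1$ submersions whose kernels $\ker DQ_j$ are pairwise distinct at every point. Let $P(z,v_1,\dots,v_d)$ be a polynomial in the variables $v_j\in\mathbb R^{m_j}$, affine in each $v_j$ separately, with coefficients in $C^1(U)$. Suppose that*
$$P\bigl(z,v_1(Q_1z),\dots,v_d(Q_dz)\bigr)=0\tag{1}$$
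*has a continuous solution on $U$. Then for every $\varepsilon>0$ it has a $C^1$ solution on some nonempty open subset, differing there from the given solution by less than $\varepsilon$.*

The given solution need not be differentiable. For example, in $a(x,z)+b(y,z)$ one can move any function of $z$ from $a$ to $b$. The proof has to find and remove all freedom of this kind (§§5–7). It also needs a domain on which estimates close up without shrinking (§4).

Three classical ideas are used: integrating a functional equation to gain regularity (see [7]), Lyapunov–Schmidt reduction, and deflation of singular equations (see [10]).

## 2. Theorem 2 implies Theorem 1 and the Corollary

Let $f$ be hypertranscendental and let $q_1,\dots,q_N$ be as above. We may shrink $U$ freely; for the second assertion we first arrange that some coefficient is nowhere zero.

By the constant rank theorem, we may assume that each term of type (a) is a $C^1$ function of a submersion $Q_k:U\to\mathbb R^{n-1}$ whose components are earlier terms. We may also assume that any two $Q_k$ either have distinct kernels everywhere or are $C^1$ functions of each other.

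Let $\mathfrak u$ be a maximal filter of nonempty open subsets of $U$. Every nonempty open subset belongs to such a filter. If finitely many open sets have union dense in a member of $\mathfrak u$, then one of them is in $\mathfrak u$. Hence the germs along $\mathfrak u$ of continuous functions form a field $K$.

Define subrings $R_k\subset K$. Put $R_n=\mathbb R[q_1,\dots,q_n]$. To get $R_k$ from $R_{k-1}$, adjoin in case (a) all germs $h\circ Q_k$ with $h$ continuous on an open set. In case (b), adjoin all $(\partial^\beta g_k)(q_{i_1},\dots,q_{i_p})$. By the chain rule, $R_k$ contains $q_1,\dots,q_k$ and their first derivatives. Theorem 1 therefore follows from this claim.

**Claim.** *For every $k\ge n$ and every $\mathfrak u$, the $\partial^\alpha f$ are algebraically independent over $R_k$.*

The case $k=n$ is the hypothesis. Assume the claim for $k-1$.

In case (b), $R_k$ is algebraic over $R_{k-1}$. Indeed, the domain of a semialgebraic function is a finite union of semialgebraic sets, on each of which the function is a root of a polynomial with nonvanishing leading coefficient [2, §2.6]. So the claim persists.

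In case (a) we may assume that $Q_k$ is not a function of an earlier $Q_j$. Suppose the claim fails. Then for some $\mathfrak u$ there is a nonzero polynomial in variables $T_\alpha$,
$$G=\sum_{a=1}^m(b_a\circ Q_k)\,G_a,\qquad G_a\in R_{k-1}[T],$$
that vanishes at $T_\alpha=\partial^\alpha f$. Choose $m$ minimal over all $\mathfrak u$.

Each coefficient of $G_a$ is a finite sum of products $c\prod_j h_j\circ Q_j$. Here $j<k$ runs over inequivalent submersions, and $c$ is a polynomial in the coordinates and the generators of type (b), so $c$ is $C^1$. Treat every occurring $h_j$ and $b_a$ as a separate unknown. The relation is then an equation of the form (1).

By Theorem 2, on a smaller open set we may replace all these unknowns by $C^1$ functions, keeping some coefficient of $G$ nowhere zero. Take a new $\mathfrak u$ containing that set. The coefficients of each $G_a$ are now $C^1$, and their first derivatives lie in $R_{k-1}$.

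The maximal minors of $DQ_k$ give a nowhere zero vector field $X=\sum X^b\partial_b$ with $XQ_k=0$ and $X^b\in R_{k-1}$. Let $\mathsf D$ be the derivation that acts by $X$ on $C^1$ coefficients and satisfies $\mathsf DT_\alpha=\sum_bX^bT_{\alpha+e_b}$. The polynomial
$$G_1\,\mathsf DG-G\,\mathsf DG_1=\sum_{a=2}^m(b_a\circ Q_k)\,(G_1\,\mathsf DG_a-G_a\,\mathsf DG_1)$$
vanishes at the derivatives of $f$. By minimality it is zero, and $G_1\neq0$. Thus $H=G/G_1$ satisfies $\mathsf DH=0$.

Suppose $H$ involves some $T_\alpha$, and let $\mu$ be the largest order that occurs. For $|\beta|=\mu+1$, the coefficient of $T_\beta$ in $\mathsf DH$ equals the coefficient of $\xi^\beta$ in the nonzero polynomial
$$\Bigl(\sum_{|\alpha|=\mu}\frac{\partial H}{\partial T_\alpha}\xi^\alpha\Bigr)\Bigl(\sum_bX^b\xi_b\Bigr).$$
This contradicts $\mathsf DH=0$. So $H\in K^\times$, and $G_1$ vanishes at the derivatives of $f$. That contradicts the claim for $k-1$. ∎

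**Proof of the Corollary.** A polynomial relation among analytic functions continues analytically. So $\zeta(x,s)$ is hypertranscendental by [11, Theorem 2].

For $f$ we use Ostrowski's gap argument. Put $\vartheta=(x\partial_x,y\partial_y,z\partial_z)$. Suppose that $G\in\mathbb R[x,y,z][T]$ is nonzero, vanishes at $T_\alpha=\vartheta^\alpha f$, and has the least possible degree $m$ in $T$. Then the power series $(\partial G/\partial T_\alpha)[f]$ are not all zero. Let $z^\mu$ be the lowest power of $z$ occurring in them, with coefficients $g_\alpha(x,y)$. If $f_k$ is the sum of the first $k-1$ terms of $f$, then
$$0=G[f_k]+\sum_\alpha\frac{\partial G}{\partial T_\alpha}[f]\;\vartheta^\alpha(f-f_k)+O(z^{2\cdot k!}).$$
The first term has degree at most $m(k-1)!+O(1)$ in $z$. For large $k$, the coefficient of $z^{k!+\mu}$ therefore gives $\sum_\alpha g_\alpha\,k^{\alpha_1}2^{k\alpha_2}(k!)^{\alpha_3}=0$. This is impossible, because these sequences have distinct orders of growth. ∎

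## 3. Normalizations

The rest of the paper proves Theorem 2. It suffices to treat dimension three: in dimension two, apply that case to the maps $(Q_j,z_3)$ on $U\times\mathbb R$ and then fix $z_3$. From now on $n$ is a running index. We write $v(z)$ for $(v_j(Q_jz))_j$.

In this section we shrink $U$ finitely many times. We end with a ball, such that everything stated holds near its closure.

**A minimal solution.** Consider all continuous solutions on nonempty open subsets of $U$ that differ everywhere by less than $\varepsilon$ from the given one. Choose one with as many constant scalar components as possible. Rename it $v$ and its domain $U$. Absorb the constant components into $P$ and discard indices with $m_j=0$. If none remain, we are done. Otherwise it suffices to find $C^1$ solutions arbitrarily close to $v$. Put
$$\pi_j(z)=\frac{\partial P}{\partial v_j}(z,v(z))\in(\mathbb R^{m_j})^*.$$

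**Leaves.** Let $X_j=\ker DQ_j$. Choose a linear function $y$ such that every $(Q_j,y)$ is a $C^1$ coordinate system, with inverse $\psi_j(t,y)$. We call $U\cap Q_j^{-1}(t)$ the *$j$-leaf $t$*. For $l\ne i$, let $\delta_{il}(z)$ be the line $DQ_i(z)X_l(z)\subset\mathbb R^2$.

**Clusters.** Go through the pairs $i\ne j$. If on some open subset there is a $C^1$ function $\phi$ without critical points such that $d\phi(X_i)=d\phi(X_j)=0$, shrink $U$ to that subset. Shrink further so that each $d\phi(X_l)$ vanishes everywhere or nowhere. The set of $l$ for which it vanishes is a *cluster*.

We keep one function $\phi$ for each cluster and write $j\in\phi$ for membership. Two indices are *linked* if they lie in a common cluster. Level sets of $\phi$ are *slices*. For $j\in\phi$ we regard $\phi$ also as a function of $t=Q_jz$, and use $C^1$ coordinates $t=(x,s)$ with $s=\phi(t)$.

The following facts are linear algebra.

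* **(W1)** Two distinct clusters share at most one index, and their differentials are independent.
* **(W2)** On a slice of $\phi$, each $Q_l$ with $l\notin\phi$ is a local diffeomorphism. For distinct $i,j\in\phi$, the function $x\circ Q_i$ has nonzero derivative along $j$-leaves.
* **(W3)** Let $j\ne i\ne l$, $z=\psi_j(t,y)$ and $z'=\psi_i(Q_iz,y')$. The map $(y,y')\mapsto Q_lz'$ is a local diffeomorphism wherever $\delta_{ij}(z)\ne\delta_{il}(z')$. This inequality always holds if $i,l$ lie in a cluster not containing $j$.

Put $M=d+\max m_j$. A *$j$-tuple* consists of $M$ points $z_a=\psi_j(t,y_a)$ on one $j$-leaf. It is *good* if

* any $m_j$ of the covectors $\pi_j(z_a)$ are independent, and
* for each $l\neq j$ not linked to $j$, the lines $\delta_{jl}(z_a)$ are distinct.

**Lemma 3.** *If $j\neq l$ are not linked, then $\delta_{jl}$ is not a function of $Q_j$ on any open set. Good $j$-tuples form a dense open set of $j$-tuples.*

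*Proof.* Suppose $\delta_{jl}=\delta\circ Q_j$ on an open set. After a linear change, write $Q_l=(\xi,\eta)$ with $d\xi(X_j)\ne0$. On a small level surface $\Sigma$ of $\xi$, the map $Q_j$ is a diffeomorphism. The $C^1$ function $\eta\circ(Q_j|_\Sigma)^{-1}$ has differential with kernel $\delta$. Its composite with $Q_j$ has no critical points and is constant along $X_j$ and $X_l$. So $j,l$ are linked.

It follows that the second condition of goodness is dense. Both conditions are open.

Suppose $\det(\pi_j(\psi_j(t,y_a)))_{a\le m_j}$ vanishes on an open box. Take the largest $\rho<m_j$ such that the first $\rho$ covectors are independent at some point of the box. Fix $y_1,\dots,y_\rho$ there and let $t,y_{\rho+1}$ vary. We obtain a continuous vector $k(t)\ne0$ with $\pi_j(z)k(Q_jz)=0$ on an open set.

Since $P$ is affine in $v_j$, replacing $v_j(t)$ by $v_j(t)+c(t)k(t)$ gives another solution there. Locally a small continuous $c$ makes one more component constant. This contradicts minimality. ∎

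## 4. A closed system of leaves

Equation (1) determines $v_j(t)$ from the other unknowns at a good tuple on the leaf $t$. We construct compact sets of leaves that are closed under this operation.

Fix a nonempty index set $J$ and a nonempty open set $V\subset U$. A *family* is a collection $A=(A_j)_{j\in J}$ of open sets $A_j\subset Q_j(U)$. Set operations on families are componentwise.

For $\kappa>0$, let $\Gamma_j^\kappa(A)$ be the open set of those $t$ for which there are closed intervals $Y_1,\dots,Y_M$ of length $\kappa$ with the following property. Every tuple $(\psi_j(t,y_a))_a$ with $y_a\in Y_a$ is good, and each of its points $z$ satisfies
$$\operatorname{dist}(z,\mathbb R^3\setminus V)>\kappa,\qquad Q_iz\in A_i\quad(i\in J\setminus\{j\}).$$

Write $B\prec A$ if, for some $\kappa$, each $\overline{B_j}$ is covered by $\Gamma_j^\kappa(A)$ and finitely many *exceptional curves* $\{\phi=\text{const}\}$ with $\phi\ni j$. This relation is compatible with finite unions. A *$J$-core in $V$* is a nonempty family with $A\prec A$. A core provides points $z\in V$ with $Q_jz\in A_j$ for all $j\in J$.

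**Proposition 4.** *For every $J$ and $V$ there is a $J$-core in $V$.*

We first work in one slice $\{\phi=s\}$, with $J\subset\phi$. Let $\mathcal G=(\mathcal G_j)$ consist of relatively open sets of $j$-tuples in this slice. For a family $A$ of open subsets of the lines $\phi=s$, let $\Gamma_{\mathcal G}(A)_j$ be the set of leaves carrying a tuple of $\mathcal G_j$ whose points satisfy $Q_iz\in A_i$ for all $i\in J\setminus\{j\}$. Call $A$ *$\mathcal G$-closed* if $A\Subset\Gamma_{\mathcal G}(A)$.

**Lemma 5.** *If $A$ is $\mathcal G$-closed and $\mathcal G'$ is open and dense in $\mathcal G$, then the $\mathcal G'$-closed families cover a dense subset of $A$.*

*Proof.* Write $\Gamma,\Gamma'$ for the two operators. For any $B$, the family $\Gamma'(B)$ is dense in $\Gamma(B)$. By (W2), moving points along their leaf shows that neither operator changes when its argument is replaced by a dense open subfamily.

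Thus $A'=A\cap\Gamma'(A)$ is dense in $A$, and $A\Subset\Gamma(A')$. By compactness, $A\subset\Gamma(B)$ for some $B\Subset A'$. Then $A''=A\cap\Gamma'(B)$ is dense in $A$, and
$$B\Subset\Gamma'(A)=\Gamma'(A'').$$
So every sufficiently large $B'\Subset A''$ satisfies $B\Subset\Gamma'(B')$, as well as $B'\Subset\Gamma'(B)$. The families $B\cup B'$ are $\mathcal G'$-closed and cover $A''$. ∎

A *slice core in $V$* is a nonempty $\mathcal G$-closed family, where $\mathcal G$ consists of the good tuples in $V$ on the slice. By compactness, a slice core $A$ remains one on nearby slices. For a short open interval $I\ni s$, the family $A\times I$ is a $J$-core in $V$. The endpoints of $I$ give the exceptional curves.

**Proof of Proposition 4.** We use induction on $|J|$. If $|J|=1$, take a small disc around a leaf carrying a good tuple in $V$.

*Case 1: $J$ lies in a cluster $\phi$.* By Baire's theorem, some slice meeting $V$ has its good tuples dense among all its tuples. Take $C^1$ coordinates $\xi\in\mathbb R^2$ on this slice, centred in $V$. After translations, $x\circ Q_j=g_j\cdot\xi+o(|\xi|)$, with the $g_j$ pairwise independent.

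Put $A_j=(-\rho|g_j|,\rho|g_j|)$ for small $\rho$. Each leaf in $\overline{A_j}$ meets the line $\mathbb Rg_j$ at a point of norm at most $\rho+o(\rho)$. There $x\circ Q_i\in A_i$ for $i\neq j$, by the strict Cauchy–Schwarz inequality. So $A$ is closed for the set of all tuples in $V$. Lemma 5 gives a slice core, and hence a core.

*Case 2: $|J|\ge2$ and $J$ lies in no cluster.* Call two points of $V$ equivalent if they are joined by a finite chain in $V$ whose consecutive points share a $j$-leaf for some $j\in J$.

Some map in (W3), with indices in $J$ and points in $V$, is a local diffeomorphism. If $J$ has an unlinked pair $i,j$, take $l=j$ and use Lemma 3. Otherwise take $i,l$ in a cluster and $j$ outside it. Hence some equivalence class has interior. Since the $Q_j$ are open maps, this class is open. Replace $V$ by it.

Let $V^*$ be the set of $z\in V$ such that, for all distinct $i,j\in J$:

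1. if $i,j$ are unlinked, the $i$-leaf of $z$ carries a good tuple in $V$ whose points $z'$ satisfy $\delta_{il}(z')\ne\delta_{ij}(z)$ for all $l\ne i$;
2. if $i,j\in\phi$, then $Q_iz$ belongs to a slice core in $V$ for $J\cap\phi$.

By Lemma 3 and Case 1, $V^*$ is open and dense in $V$. Choose $z_0\in V$ and discs $A^0_j\ni Q_jz_0$ such that every leaf in $\overline{A^0_j}$ carries a good tuple in $V^*$.

Call a family $B$ *admissible* if $B\prec B\cup A^0$. Finite unions of admissible families are admissible. Let $\Omega$ be the union of $A^0$ and all admissible families. For $J'\subset J$ put
$$O_{J'}=\{z\in V: Q_lz\in\Omega_l\text{ for all }l\in J\setminus J'\}.$$
Then
$$\text{every $J'$-core $B'$ in $O_{J'}$ is contained in $\Omega$.}\tag{2}$$
Indeed, the tuples used by $B'$ lie in a compact subset of $O_{J'}$. Its images under the $Q_l$, $l\in J\setminus J'$, are covered by $B\cup A^0$ for one admissible $B$. Then $B\cup B'$ is admissible.

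*Each $\Omega_j$ is dense in $Q_j(V)$.* By induction, every nonempty open subset of $V\cap Q_j^{-1}(\Omega_j)$ has a $(J\setminus\{j\})$-core. By (2), it therefore meets $O_\emptyset$. So if $O_\emptyset$ is dense near one point of a $j$-leaf, it is dense near every point of that leaf in $V$. Since $z_0\in O_\emptyset$ and $V$ is one equivalence class, $O_\emptyset$ is dense in $V$.

*Closing up.* Fix $t\in\overline{A^0_j}$ and $i\in J\setminus\{j\}$. We claim that $Q_i\psi_j(t,y)\in\Omega_i$ for a dense open subset of those $y$ with $\psi_j(t,y)\in V^*$.

Suppose $i,j$ are unlinked. Use the tuple in condition 1. By (W3) and the density of the $\Omega_l$, arbitrarily small changes of $y$ and of this tuple put all its points in $O_{\{i\}}$. Now apply (2) with $J'=\{i\}$.

Suppose $i,j\in\phi$. By (W2), $O_{J\cap\phi}$ is dense in *every* slice of $V$. Apply Lemma 5 to the slice core in condition 2. A dense subset of it is covered by slice cores in $O_{J\cap\phi}$, and so lies in $\Omega$ by (2). The claim follows from (W2).

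Thus each $t\in\overline{A^0_j}$ carries a good tuple whose points satisfy $Q_iz\in\Omega_i$ for all $i\in J\setminus\{j\}$. By compactness, $A^0\prec B\cup A^0$ for some admissible $B$. Then $B\cup A^0$ is a core. ∎

**The domain.** Take a core $A$ for all indices, in $U$. For each cluster, let $I_\phi$ be a bounded open interval containing $\phi(\overline U)$, with small closed intervals around the exceptional values removed. Define open sets
$$\begin{aligned}
D_j&=\{t\in A_j:\ \phi(t)\in I_\phi\text{ for all }\phi\ni j\},\\
E_j&=\{z\in U:\ Q_iz\in A_i\text{ for }i\ne j,\ \ \phi(z)\in I_\phi\text{ for }\phi\not\ni j\},\\
E&=\{z\in U:\ Q_iz\in D_i\text{ for all }i\}=E_j\cap Q_j^{-1}(D_j).
\end{aligned}$$
If $j\notin\phi$, the derivative of $\phi$ along $j$-leaves is bounded away from zero. So if the removed intervals are short compared with $\kappa$, then:

**(H)** *Every $t\in\overline{D_j}$ carries a good $j$-tuple in $E_j$.*

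We take them short enough that $E\neq\emptyset$. Note that $E_j\cap Q_j^{-1}(\overline{D_j})\subset\overline E$.

We will need to shrink the sets $I_\phi$ further. Let $I^{(n)}$ be an increasing sequence of subsets of $I_\phi$ with dense union, each a finite union of open intervals with disjoint closures. *Thinning* means replacing $I_\phi$ by $I^{(n)}$ for sufficiently large $n$. By compactness, (H) survives thinning, even for all $t$ in the original $\overline{D_j}$. Also $E$ remains nonempty.

## 5. The linearized equation on a slice

An *algebra* will mean a finite-dimensional commutative local $\mathbb R$-algebra with residue field $\mathbb R$. The residue of an element is its *real part*. Analytic maps extend to algebra-valued arguments by Taylor expansion.

Given an algebra $\mathcal A_\phi$ for each cluster, put $\mathcal A_j=\bigotimes_{\phi\ni j}\mathcal A_\phi$ and $\mathcal A=\bigotimes_\phi\mathcal A_\phi$. A *prolonged solution* consists of continuous maps $w_j:\overline{D_j}\to\mathcal A_j^{m_j}$ with real parts $v_j$, such that $P(z,w(z))=0$ in $\mathcal A$ on $E$.

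Fix one. Let $P_j(z):\mathcal A_j^{m_j}\to\mathcal A$ be the derivative of $P$ with respect to $v_j$ at $(z,w(z))$. At any $m_j$ points of a good tuple these maps are jointly injective, because a matrix with invertible real part is invertible.

By (H), there is a continuous $\chi\ge0$, compactly supported in $E_j$, that is positive on a good tuple of each leaf in $\overline{D_j}$. Fix Euclidean structures and put $\mu_j=(\int\chi P_j^*P_j\,dy)^{-1}\chi P_j^*$. For $t\in\overline{D_j}$ this gives
$$\int\mu_j(t,y)P_j(\psi_j(t,y))\,dy=\mathrm{Id}.\tag{3}$$
Define $\mathsf S_jg(t)=\int\mu_j(t,y)\,g(\psi_j(t,y))\,dy$.

Now fix a cluster $\phi$. For $s\in\overline{I_\phi}$, define $E^s$ and $D_j^s$ ($j\in\phi$) by replacing the condition $\phi\in I_\phi$ by $\phi=s$. These sets are relatively open in their slices, and they lie in $\overline E$ and $\overline{D_j}$. For $h=(h_j)_{j\in\phi}$ put
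$$Lh=\sum_{j\in\phi}P_j\cdot(h_j\circ Q_j),\qquad N_\phi(s)=\Bigl\{h\in\prod_{j\in\phi} L^\infty(D^s_j):Lh=0\text{ a.e. on }E^s\Bigr\}.$$

Let $\mathsf S=(\mathsf S_j)_{j\in\phi}$. By (3) and (W2), $\mathsf SL=\mathrm{Id}+T$, where $T$ is an integral operator in $x$ with a continuous compactly supported kernel. It acts on each slice separately. Approximating the kernel by means of a fine partition of unity gives
$$T=T_0+e\,\ell,\qquad \|T_0\|\le\tfrac12,\qquad (\ell h)(s)=\sum_{i\in\phi}\int b_i(x,s)h_i(x,s)\,dx\in\mathbb R^p .$$
Here $e$ is a continuous matrix function. Each $b_i$ is a compactly supported $C^1$ matrix function whose support meets the line $\phi=s$ inside $D_i^s$. These operators act both on $\prod C(\overline{D_j})$ and on each $\prod L^\infty(D_j^s)$.

With the continuous matrix function $H=-(\mathrm{Id}+T_0)^{-1}e$, we obtain
$$h=H\ell h+(\mathrm{Id}+T_0)^{-1}\mathsf SLh.\tag{4}$$
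Consequently $\ell$ maps $N_\phi(s)$ isomorphically onto
$$\{\theta\in\mathbb R^p:\ (\ell H\theta)(s)=\theta,\ \ LH\theta=0\text{ on }E^s\}.\tag{5}$$

## 6. Making the kernels integrable

Let $\Phi$ be a set of clusters. A *deformation of $w$ along $\Phi$* is a collection $W_j(t;\epsilon)$, with $\epsilon=(\epsilon_\phi)_{\phi\in\Phi}$ and $\epsilon_\phi\in\mathbb R^{r_\phi}$, such that:

* $W_j$ is analytic in $\epsilon$ near $0$, with values in $C(\overline{D_j},\mathcal A_j^{m_j})$;
* $W_j$ depends only on those $\epsilon_\phi$ with $\phi\ni j$;
* $W(\cdot\,;0)=w$, and $P(z,W(z;\epsilon))=0$ on $E$.

The number $r_\phi$ may depend on the component of $I_\phi$; unused coordinates are then ignored. The deformation is *complete* if, for all $\phi\in\Phi$ and $s\in\overline{I_\phi}$, the $r_\phi$ derivatives $\partial W/\partial\epsilon_\phi$ at $0$ form a basis of $N_\phi(s)$.

**Proposition 6.** *After thinning, there is a prolonged solution with a complete deformation along all clusters.*

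**Lemma 7.** *Completeness along $\Phi$ survives thinning $I_\phi$, for $\phi\notin\Phi$.*

*Proof.* Carry out §5 for a cluster $\phi'\in\Phi$. We can choose the supports of the $\mu_j$ and $b_i$ inside the sets belonging to one fixed $I^{(n_0)}$. Then (5) holds with the same $H$ and $\ell$ for the original domain and for all $n\ge n_0$.

By (W1), the thinned versions of $E^s$ have dense union in $E^s$. So for each $s$, the conditions at finitely many points of one of them already cut (5) down to dimension $r_{\phi'}$. This upper bound persists for nearby $s$. By compactness one $n$ works for all $s$. The derivatives of $W$ stay independent because their images under $\ell$ are unchanged. ∎

For the next lemma, a *germ* is a Banach-valued map that is analytic in a finite-dimensional variable and depends on a parameter $s$ in a compact interval. Analyticity is meant with values in continuous functions of $s$. Two germs are *equivalent* if, after a change of coordinates of this kind, each is the product of the other by an operator-valued germ. Equivalence is preserved by extension to algebras.

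A germ is *clean* if it is equivalent to a linear coordinate projection at $0$. A clean germ has a family of zeros whose tangent space is the whole kernel of its differential. It remains clean after extension to an algebra.

**Lemma 8 (deflation).** *Let $F(s,\theta)$, $\theta\in\mathbb R^p$, be a germ with $F(s,0)=0$. On some subinterval there are an algebra $\mathcal B$ and a continuous $\vartheta(s)\in\mathcal B^p$ with real part $0$, such that the extension of $F$ to $\mathcal B^p$ is clean at $\vartheta(s)$.*

*Proof.* Suppose the current germ is equivalent to $(\sigma,F'(\theta'))$ in coordinates $(\sigma,\theta',\eta)$ centred at the base point. Initially $F'=F$. Let $\nu$ be the least order of vanishing of $F'(s,\cdot)$ at $0$ as $s$ varies. If $\nu=\infty$, the germ is clean.

If $\nu=1$, then on a subinterval some continuous linear functional of $F'$ can serve as the coordinate $\theta'_1$. Then $F'$ is equivalent to $(\theta_1',F'|_{\theta_1'=0})$. Moving $\theta_1'$ into $\sigma$ lowers $\dim\theta'$.

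If $2\le\nu<\infty$, let $q=\dim\theta'$. Extend to $\mathbb R[\iota_1,\dots,\iota_q]/(\iota_1,\dots,\iota_q)^2$, at the point $\sigma=\eta=0$, $\theta'=(\iota_1,\dots,\iota_q)$. Write the new variables as $\sigma+\sum\iota_a\sigma^a$ and $\theta'+\sum\iota_a\theta^a$, and similarly for $\eta$. The extended germ is
$$\bigl(\sigma,\ (\sigma^a)_a,\ F'(\theta'),\ (DF'(\theta')\theta^a)_a\bigr).$$
The matrix $(\theta^a)_a$ is near the identity. So this germ is equivalent to $(\sigma,(\sigma^a)_a,F',DF')$, which has the same $\dim\theta'$ and order $\nu-1$.

The pair $(\dim\theta',\nu)$ decreases lexicographically, so the process ends. ∎

**Proof of Proposition 6.** Start with $w=v$ and $\Phi=\emptyset$. Suppose $W$ is complete along $\Phi$, and let $\phi\notin\Phi$. We use the notation of §5 for $\phi$.

*Step 1: reduction to finitely many variables.* For small $\theta\in\mathbb R^p$, consider the equation
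$$\mathsf S\,P(\cdot,w+h)=e\,(\ell h-\theta)\tag{6}$$
for $h\in\prod_{j\in\phi}C(\overline{D_j})$, where $h_l=0$ for $l\notin\phi$. Its linear part in $h$ is $\mathrm{Id}+T_0$. So it has an analytic solution $h(\theta)$ with $h(0)=0$.

For $j\in\phi$, let $\epsilon^j$ be $\epsilon$ with all $\epsilon_{\phi'}$, $\phi'\not\ni j$, set to zero. Define $Z_j(t;\theta,\epsilon)$ by
$$\mathsf S_jP\Bigl(\cdot\,,\ Z_j,\ \bigl(w_i+h_i(\theta)\bigr)_{i\in\phi\setminus\{j\}},\ \bigl(W_l(\epsilon^j)\bigr)_{l\notin\phi}\Bigr)=e_j\,(\ell h(\theta)-\theta).\tag{7}$$
For each $t$ this is a linear equation in $Z_j$ with matrix near the identity. Put $Z_l=W_l$ for $l\notin\phi$.

By (W1), $W_i(\epsilon^j)=w_i$ for $i\in\phi\setminus\{j\}$. Hence $Z(0,\epsilon)=W(\epsilon)$. Define
$$F(s,\theta)=\Bigl(\rho(z)\,P\bigl(z,Z(z;\theta,\epsilon)\bigr)\big|_{\phi(z)=s},\ \ (\ell h(\theta))(s)-\theta\Bigr),\qquad \rho=\operatorname{dist}(\cdot,\mathbb R^3\setminus E).$$
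We regard the first entry, extended by zero outside $E$, as a continuous function of $\epsilon$ and of two coordinates on the slice. Then $F$ takes values in a fixed Banach space, and $F(s,0)=0$.

*Step 2: deflation.* Lemma 8 applies inside every subinterval of $I_\phi$. Choose a sequence of disjoint compact intervals supplied by it, with dense union. Thin $I_\phi$ to finitely many of their interiors, using Lemma 7. The retained slices are unchanged.

Let $\mathcal B$ be the tensor product of the finitely many algebras obtained. We have zeros $\vartheta(s,\eta)\in\mathcal B^p$ of $F$, with $\eta\in\mathbb R^r$ and $r$ locally constant. Their $\eta$-derivatives form a basis of $\ker DF(s,\vartheta(s,0))$. Therefore
$$W'(\epsilon,\eta)=Z\bigl(\vartheta(\phi,\eta),\epsilon\bigr)$$
solves (1) on $E$, with $\mathcal A_\phi$ replaced by $\mathcal A_\phi\otimes\mathcal B$.

For each $s$, the kernel of $DF$ is cut out by finitely many linear conditions. These can be taken from the second entry of $F$ and from Taylor coefficients in $\epsilon$ of the first entry at individual points. The same conditions suffice for nearby $s$. By compactness, there is a $k$ such that for all $s$ the Taylor coefficients of order at most $k$ suffice.

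*Step 3: adjoining the Taylor coefficients.* For $\phi'\in\Phi$, tensor $\mathcal A_{\phi'}$ with
$$\mathcal J_{\phi'}=\mathbb R[\epsilon_{\phi'}]/(\epsilon_{\phi'})^{k+1}.$$
Let $\hat\epsilon$ be the image of $\epsilon$ in these algebras. Put
$$w''=W'(\hat\epsilon,0),\qquad W''(\gamma,\eta)=W'(\hat\epsilon+\gamma,\eta),\qquad\gamma_{\phi'}\in\mathcal J_{\phi'}^{\,r_{\phi'}}.$$
Then $W''$ is a deformation of $w''$ along $\Phi\cup\{\phi\}$. We call $\mathcal B$ and the $\mathcal J_{\phi'}$ the *new factors*. It remains to check completeness.

*Completeness at $\phi$.* Let $g\in N_\phi(s)$ for $w''$. Then $\tilde w=w''+\iota g$, with $\iota^2=0$, solves (1) on $E^s$. Put $\tilde h=\tilde w|_{\hat\epsilon=0}-w$ and
$$\tilde\theta=\ell\tilde h=\vartheta(s,0)+\iota\theta_1.$$
On this slice $\tilde h$ satisfies (6) and $\tilde w_j$ satisfies (7), both sides being zero.

The linear parts of these equations are invertible. Induction on powers of the ideal generated by the new nilpotents therefore gives first $\tilde h=h(\tilde\theta)$ and then $\tilde w=Z(\tilde\theta,\hat\epsilon)$. So $\theta_1$ determines $g$. By the choice of $k$, it lies in $\ker DF$. Hence $\dim N_\phi(s)\le r$. The $r$ derivatives of $W''$ in $\eta$ are independent, since $\ell$ recovers $\vartheta$.

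*Completeness at $\phi'\in\Phi$.* First reduce $\mathcal J_{\phi'}$ to $\mathbb R$, and consider a kernel element $g=(g_j)_{j\in\phi'}$ of the resulting linearized equation. Reducing all other new factors to $\mathbb R$ sends $g$ to the old kernel $N_{\phi'}(s)$.

This map is injective. Suppose the image of $g$ is zero, fix $j\in\phi'$, and reduce only the new factors of the clusters not containing $j$. By (W1), every $g_i$ with $i\ne j$ becomes zero, while $g_j$ is unchanged. The equation and (H) then force $g_j=0$.

Filtering by a composition series of ideals of $\mathcal J_{\phi'}$ now shows that the kernel for $w''$ has dimension at most $r_{\phi'}\dim\mathcal J_{\phi'}$. This is the number of real parameters in $\gamma_{\phi'}$. The derivative of $W''$ in $\gamma_{\phi'}$ is injective, because its leading terms in this filtration reduce to the old basis.

So $W''$ is complete. Repeat for every cluster. ∎

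## 7. Choosing the solution

Take $w$ and $W$ from Proposition 6. For each cluster, the matrix $\ell\,\partial_{\epsilon_\phi}W$ at $\epsilon=0$ is injective and continuous in $s$. Choose a smooth matrix $\Lambda(s)$ such that $\Lambda\ell\,\partial_{\epsilon_\phi}W$ is invertible. Put $\ell_\phi=\Lambda\ell$.

Uniformly in $s\in\overline{I_\phi}$, we have
$$\|h\|_\infty\le C\bigl(\|Lh\|_{L^\infty(E^s)}+|\ell_\phi h|\bigr),\qquad h\in\prod_{j\in\phi}L^\infty(D_j^s).\tag{8}$$
To see this, consider $|\ell H\theta-\theta|+\sup_{E^s}|LH\theta|+|\Lambda\theta|$. It is lower semicontinuous in $(s,\theta)$, and positive for $\theta\neq0$ by (5) and completeness. So it is bounded below by a fixed positive multiple of $|\theta|$. Apply this to $\theta=\ell h$ and use (4).

For small continuous functions $\epsilon_\phi$ on $\overline{I_\phi}$, put
$$u_j(t)=W_j\bigl(t;(\epsilon_\phi(\phi(t)))_{\phi\ni j}\bigr).$$
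Then $u$ solves (1) on $E$.

**Lemma 9.** *There are arbitrarily small $\epsilon_\phi$ such that every $\ell_\phi u$ is a $C^1$ function on $\overline{I_\phi}$.*

*Proof.* The map $\Theta:(\epsilon_\phi)\mapsto(\ell_\phi u)$ is $C^1$ near zero in $\prod_\phi C(\overline{I_\phi},\mathbb R^{r_\phi})$. The diagonal blocks of $D\Theta(0)$ are invertible multiplication operators.

An off-diagonal block integrates $\epsilon_{\phi'}\circ\phi'$ along level curves of $\phi$. By (W1), it is an integral operator with continuous kernel, and so is compact. Thus $D\Theta(0)$ is Fredholm.

Its range has a finite-dimensional complement $Y$ consisting of $C^1$ functions. By the submersion theorem, $\Theta(\mathcal N)+Y$ has interior for every neighbourhood $\mathcal N$ of zero. It therefore contains a $C^1$ function, and so does $\Theta(\mathcal N)$. ∎

Fix such a $u$. From now on $P_j$ and $L$ are evaluated at $u$. We take $u$ so close to $w$ that (8) still holds, with the same $\ell_\phi$. By compactness we may also assume that each leaf in $\overline{D_j}$ has a good tuple in $E_j$ at any $m_j$ points of which the new maps $P_j$ are jointly injective. We construct $\mu_j$ satisfying (3) for these maps.

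The real part of $u$ is a real solution of (1) on $E$, as close to $v$ as we wish. So the next proposition completes the proof of Theorem 2.

## 8. Differentiability

**Proposition 10.** *Each $u_j$ is $C^1$ on $D_j$.*

Consider positive sequences $r_n\to0$ and $\omega_n$, with $r_n/\omega_n\to c$, such that
$$|u_j(t)-u_j(t')|\le C\omega_n\bigl(1+|t-t'|/r_n\bigr)\tag{9}$$
for all $j$, all $n$ and all $t,t'\in\overline{D_j}$. We treat two cases together: either $c=0$, or $c=1$ and $u$ is Lipschitz.

Call a limit *determined* if it is zero when $c=0$, and, when $c=1$, depends only on the limiting points and directions and not on the sequences. Weak convergence is tested against continuous functions of compact support.

**Lemma 11.** *Let $f_n\to f$ uniformly on an open set. Assume that $f_n$ satisfies (9) with index $n$, and that $f$ is Lipschitz if $c=1$. Let $\alpha_n,\beta_n$ converge locally in $C^1$ to a submersion $\alpha$ into that open set, and let $(\beta_n-\alpha_n)/r_n\to\sigma$ locally uniformly. Then*
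$$\frac{f_n\circ\beta_n-f_n\circ\alpha_n}{\omega_n}\rightharpoonup c\,(Df\circ\alpha)\,\sigma,$$
*where the right side means $0$ if $c=0$.*

*Proof.* Suppose $\gamma_n\to\alpha$ in $C^1$, and $g_n\to g$ uniformly, with $g$ continuous and a common compact support. By change of variables, the pushforward densities $(\gamma_n)_*g_n$ converge in $L^1$ to $\alpha_*g$.

Let $\bar f_n$ be the mollification of $f_n$ at scale $r_n$. By (9), $(f_n-\bar f_n)/\omega_n$ is bounded. Its contribution tends to zero, since $(\beta_n)_*g-(\alpha_n)_*g\to0$ in $L^1$.

The functions $(r_n/\omega_n)D\bar f_n$ are bounded and converge to $c\,Df$ as distributions, hence weak-$*$ in $L^\infty$. Write $\bar f_n\circ\beta_n-\bar f_n\circ\alpha_n$ as an integral of $D\bar f_n$ over the maps $\alpha_n+\lambda(\beta_n-\alpha_n)$, $0\le\lambda\le1$. The first observation gives the limit. ∎

**Lemma 12.** *Let $t_n,t_n'\in\overline{D_j}$, with $t_n\to t$ and $(t_n'-t_n)/r_n\to\tau$. Then $\Delta_j=(u_j(t_n')-u_j(t_n))/\omega_n$ has a determined limit.*

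*Proof.* Let $z_n,z_n'\in\overline E$, with $z_n\to z$ and $(z_n'-z_n)/r_n\to\dot z$. The increments $\Delta_i=(u_i(Q_iz_n')-u_i(Q_iz_n))/\omega_n$ are bounded by (9). Subtracting equation (1) at the two points gives
$$\sum_iP_i(z)\Delta_i+c\,\partial_zP\cdot\dot z=o(1).\tag{10}$$
Apply this to $\psi_j(t_n,y)$ and $\psi_j(t_n',y)$, and integrate against $\mu_j(t,y)$. By (3),
$$\Delta_j=-\sum_{i\ne j}\int\mu_j(t,y)\,P_i\,\Delta_i(y)\,dy+(\text{a determined term})+o(1).\tag{11}$$
We show that each integral has a determined limit.

*Linked indices $i,j\in\phi$.* Put $s_n=\phi(t_n)$, $s_n'=\phi(t_n')$ and $s=\phi(t)$. For $l\in\phi$, consider
$$h_{l,n}(x)=\frac{u_l(x,s_n')-u_l(x,s_n)}{\omega_n}.$$
These functions are uniformly bounded, and are defined on any given compact subset of $D_l^s$ for large $n$. Pass to a subsequence along which they converge weak-$*$ to $h=(h_l)_{l\in\phi}$.

Let $\alpha_n,\beta_n$ be as in Lemma 11, with values in $D_l^s$. Then
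$$\frac{u_l(\beta_n,s_n')-u_l(\alpha_n,s_n)}{\omega_n}=h_{l,n}\circ\beta_n+\frac{u_l(\beta_n,s_n)-u_l(\alpha_n,s_n)}{\omega_n}.\tag{12}$$
The first term on the right converges weakly to $h_l\circ\alpha$, by convergence of pushforward densities. The second has a determined weak limit, by Lemma 11.

Take $C^1$ coordinates $(\xi,\phi)$ on $U$. Apply (10) to the points $(\xi,s_n)$ and $(\xi,s_n')$, with $(\xi,s)\in E^s$, and take weak limits in $\xi$. The terms with $l\notin\phi$ have determined limits by (W2) and Lemma 11. The others are covered by (12). So $Lh$ is determined on $E^s$.

The vector $\ell_\phi h$ is determined too. This follows by taking the difference of $\ell_\phi u$ at $s_n'$ and $s_n$, since both $\ell_\phi u$ and the weights defining $\ell_\phi$ are $C^1$.

By (8), $h$ is determined. In particular it does not depend on the subsequence. Now apply (12) along the $j$-leaf, which (W2) permits. The $i$-th integral in (11) has a determined limit.

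*Unlinked indices $i,j$.* By a partition of unity we may restrict $y$ to a small neighbourhood of a value with $z=\psi_j(t,y)\in E_j$. No cluster contains both $i$ and $j$, so $Q_iz\in D_i$.

Take a good $i$-tuple in $E_i$ on this leaf, as at the end of §7. Delete each point $z'$ for which $\delta_{il}(z')=\delta_{ij}(z)$ for some $l\ne i$. By goodness and (W3), at most $d-1$ points are deleted. So at least $m_i$ remain, and they lie in $E$.

For leaves near $Q_iz$, construct $\mu_i$ as in (3), supported near the remaining points. Use it to express $\Delta_i(y)$ by (11), and substitute into the $i$-th integral. The errors tend to zero by dominated convergence.

What remains, apart from determined terms, is a sum of double integrals of increments of the $u_l$, $l\ne i$, against continuous compactly supported weights. The increments are taken along the maps
$$(y,y')\longmapsto Q_l\psi_i\bigl(Q_i\psi_j(t,y),y'\bigr),$$
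with $t$ replaced by $t_n$ and $t_n'$. By (W3), the limiting maps are local diffeomorphisms into $D_l$ near the supports. Lemma 11 gives determined limits. ∎

**Proof of Proposition 10.** Suppose $u$ is not Lipschitz. For each $n$, maximize
$$|u_j(t)-u_j(t')|-n|t-t'|$$
over $j$ and $t,t'\in\overline{D_j}$. The maximum is positive. At a maximizing pair $t_n,t_n'$, put $r_n=|t_n-t_n'|$ and $\omega_n=|u_j(t_n)-u_j(t_n')|$.

Then $\omega_n>nr_n$, so $r_n\to0$ and $c=0$. Maximality gives (9). Along a subsequence, $j$ is fixed and both $t_n$ and $(t_n'-t_n)/r_n$ converge. Lemma 12 gives $\Delta_j\to0$, whereas $|\Delta_j|=1$. So $u$ is Lipschitz.

Now apply Lemma 12 with $\omega_n=r_n$. For every $t\in D_j$ and $\tau\in\mathbb R^2$, the quotient
$$\frac{u_j(t'+r\tau)-u_j(t')}{r}$$
has a limit as $(t',r)\to(t,0^+)$. Hence the directional derivatives of $u_j$ exist and are continuous. ∎

This completes the proof of Theorem 2, and with it Theorem 1 and the Corollary.
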